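\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title[Universality of the normal form of the NLS]{Universality of the normal form of the non--linear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the resonant normal form of the cubic non--linear Schr\"odinger equation on the square torus of dimension $n\ge2$ contains every finite dimensional dynamics. Each trigonometric polynomial vector field governs, exactly and for all times, the actions of finitely many Fourier modes on an invariant manifold. An arbitrarily small perturbation can also steer the solution along any prescribed path in a family of quasi--periodic tori. The full equation reproduces these motions for arbitrarily long times on every flat torus of dimension $n\geq 2$, and asymptotically as $t\to\infty$ on $\R\times\T^2$.
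\end{abstract}
\maketitle

\section{Introduction}
In this paper we ask which finite dimensional dynamics can occur in the cubic non--linear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\ii u_t+\Delta u=\kappa|u|^2u,\qquad \kappa=\pm1,
\end{equation}
on a torus of dimension $n\ge2$, and in its resonant Birkhoff normal form.

On the square torus all the linear solutions are periodic, and the motion of small solutions is decided by the normal form. This is a quartic Hamiltonian with one interaction for each rectangle with vertices in $\Z^n$. It has many finite dimensional invariant subspaces, one for each finite set of Fourier modes, or \emph{sites}, which is closed under completing rectangles. The problem of understanding the normal form was posed and attacked in \cite{PP}, where it is described near the subspaces spanned by \emph{generic} sites. On those subspaces it is integrable. We show that on the others there is no restriction at all: every finite dimensional dynamics occurs, in the sense made precise in \S\ref{main}. The equation and the torus are fixed once and for all, and the dynamics is selected by the initial datum alone.

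\subsection{Background}
For generic sites M.~Procesi and C.~Procesi \cite{PP} encode the linearized normal form in colored graphs and reduce it to constant coefficients. This leads to quasi--periodic solutions of \eqref{nls} by KAM theory \cite{PP2}. See \cite{Wa} for a different approach.

Non generic sites are the source of the known transfers of energy. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} built sets of sites on which the normal form reduces to a nearest neighbour chain, and used the heteroclinic orbits of the chain to obtain large growth of Sobolev norms. Their mechanism has been made quantitative \cite{GK}, iterated within the normal form \cite{Ha}, and carried to irrational tori \cite{GG} and to $\R\times\T^2$ \cite{HPTV}. Unbounded orbits of \eqref{nls} on $\T^2$ have recently been constructed in \cite{Ch}. Periodic exchanges of energy, for a quintic equation, appear in \cite{GT}. The closest result to ours is that of Giuliani, Guardia, Martin and Pasquali \cite{GGMP}. They found a horseshoe in the normal forms of the cubic wave, beam and Hartree equations on $\T^2$, and deduced chaotic--like exchanges on long finite time intervals. Each of these works produces one particular kind of motion.

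Theorems which realize \emph{arbitrary} dynamics are known for other equations: for parabolic equations \cite{Po}, for wave equations with a potential well \cite{T2}, and for the Euler equations \cite{T3,TdL,CMP}. There the non--linearity, or the Riemannian manifold and its dimension, are chosen according to the dynamics to be realized. We do not know of an earlier theorem of this kind for the NLS.

\subsection{Description of the methods and results}\

{\bf 1.}\quad To any connected graph we associate a finite set of sites in $\Z^2$ on which the normal form becomes a system of spins, one for each vertex, coupled along the edges. A spin is a pair of complex amplitudes. Many sites carry the same amplitude, as in \cite{CKSTT}, whose construction for a chain is the model for ours. To treat graphs with cycles we index the sites by the mod $2$ chains with a prescribed type of boundary.

{\bf 2.}\quad The main obstacle is the self--interaction $-|z_k|^2z_k$, which makes the relative phase of each spin drift. A rectangle always enters with coefficient $2$, so rectangles of equal amplitudes cannot cancel this term. We use them instead to change its sign for one half of the spin, and we add a third amplitude of constant modulus. The two halves then turn at exactly the same speed. Each spin stays on a great circle, where it is described by one angle.

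{\bf 3.}\quad Two antipodal copies of a spin respond in the same way to the other spins, while their joint reaction vanishes. This makes the couplings one--way, and one--way couplings suffice to write any trigonometric polynomial vector field (Theorem \ref{t1}). The idea of assembling a conservative system from rotations driven by other variables is present in Tao's work \cite{T1,T3}.

{\bf 4.}\quad The driving spins may be arbitrarily light. A chaotic driver of very small mass therefore moves the bulk of the solution along any path in a family of quasi--periodic tori (Theorem \ref{t2}).

{\bf 5.}\quad We then pass to the full equation (Theorems \ref{t3}, \ref{t4}, \ref{t5}). Our configurations are flexible enough to be placed, with arbitrarily small detuning, in every flat torus.

Two limits of the results should be stated at once. On a torus the full equation follows each prescribed motion on an arbitrarily long but finite interval, and we do not construct a compact chaotic invariant set for \eqref{nls} itself. Moreover the tori of Theorem \ref{t2} live on non generic sites, so they are not the KAM tori of \cite{PP2}.

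\section{Notations}
\subsection{The equation in Fourier variables}
A \emph{flat torus} is $\T^n=\R^n/2\pi\Z^n$ with a constant metric. We write $\pr kl$ for the scalar product such that $-\Delta e^{\ii k\cdot x}=|k|^2e^{\ii k\cdot x}$, $|k|^2=\pr kk$. For the \emph{square torus} it is the Euclidean product. The functions of the first two variables form an invariant subspace, so we take $n=2$ throughout. Theorems \ref{t1}, \ref{t2} and \ref{t3} then hold for every $n\geq2$.

For $a\ge0$ let $W_a$ be the Banach algebra of functions $u=\sum u_ke^{\ii k\cdot x}$ with
$$\|u\|_a:=\sum_k e^{a|k|}|u_k|<\infty .$$
Thus $W_0$ is the Wiener algebra, and for $a>0$ the norm controls all Sobolev norms. We identify a function with its Fourier coefficients, and we call $|u_k|^2$ the \emph{actions} and $M(u):=\sum|u_k|^2$ the \emph{mass}.

Let $\kappa=1$, $\e>0$, $\tau=\e^2t$ and $u(t)=\e\, e^{\ii t\Delta}v(\tau)$. Then \eqref{nls} becomes
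\begin{equation}\label{int}
\ii\dot v_k=N_k(\tau,v):=\sum_{k_1-k_2+k_3=k}e^{2\ii\tau\e^{-2}\pr{k_1-k_2}{k_3-k_2}}\,v_{k_1}\bar v_{k_2}v_{k_3}.
\end{equation}

\subsection{The normal form}
On the square torus the \emph{normal form} keeps the terms of \eqref{int} with $\pr{k_1-k_2}{k_3-k_2}=0$. Separating those with $k_2\in\{k_1,k_3\}$, it reads
\begin{equation}\label{res}
\ii\dot z_k=\big(2M(z)-|z_k|^2\big)z_k+2\sum_{R\ni k}z_{k'}z_{k''}\bar z_{k^*}.
\end{equation}
Here $R$ runs over the non degenerate rectangles with vertex $k$, the vertices $k',k''$ are adjacent to $k$, and $k^*$ is opposite to it. For $\kappa=-1$ the solutions of the normal form are the complex conjugates of those of \eqref{res}, and Theorems \ref{t1}--\ref{t3} hold with the same proofs. From now on $\kappa=1$.

A vector field on $\T^m=\R^m/2\pi\Z^m$ is \emph{trigonometric of degree $\le d$} if its components are real trigonometric polynomials of degree $\le d$ in each variable.

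\section{Main results}\label{main}
\subsection{The normal form}
\begin{theorem}\label{t1}
Given $m,d\geq1$ there is a finite set $\Lambda\subset\Z^2$, with marked sites $k_1,\dots,k_m$, $k'_1,\dots,k'_m$, such that $\C^\Lambda$ is invariant under \eqref{res} and the following holds. For every trigonometric vector field $V$ on $\T^m$ of degree $\le d$ there are a compact invariant submanifold $\TT_V\subset\C^\Lambda$ and a surjective map $y:\TT_V\to\T^m$ such that:

i)\ on $\TT_V$ we have $|z_{k_i}|^2=\frac12(1+\sin y_i)$ and $|z_{k'_i}|^2=\frac12(1+\cos y_i)$;

ii)\ the fibres of $y$ are the orbits of a torus of phase rotations which commute with the flow;

iii)\ along every solution in $\TT_V$ we have $\dot y=V(y)$.
\end{theorem}

Let us say that a flow is \emph{realized} if it is conjugate to the flow of a trigonometric vector field on an invariant subset of the open cube $(-\frac\pi2,\frac\pi2)^m$. By Theorem \ref{t1} it is then conjugate to the motion of the $m$ actions $|z_{k_i}|^2$ on an invariant set of \eqref{res}.

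\begin{corol}\label{c1}
i)\ For every $r\geq 1$, every smooth vector field on a closed manifold is a $C^r$ limit of vector fields whose flows are realized. In particular every structurally stable flow is realized up to topological equivalence.

ii)\ The flow of a polynomial vector field on $\R^m$, restricted to any compact invariant set, is realized up to a change of time.
\end{corol}

So the normal form contains all Anosov flows, up to topological equivalence, and the Lorenz attractor. It has finite dimensional subsystems of positive topological entropy. By \cite{CMP} there is a polynomial vector field tangent to a sphere which is Turing complete: a machine halts with a given output if and only if the orbit of an explicit point enters an explicit open set. By {\it ii)} one finite dimensional subsystem of \eqref{res} has the same property.

In the next theorem the set of sites does not depend on the motion. Moreover the whole solution is prescribed up to phases, and not only some marked actions.

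\begin{theorem}\label{t2}
Given $m\ge1$ there are a finite set $\Lambda\subset\Z^2$, with $\C^\Lambda$ invariant under \eqref{res}, and a continuous family of invariant tori $\TT(\zeta)\subset\C^\Lambda$, $\zeta\in[0,1]^m$, with these properties.

i)\ The flow on $\TT(\zeta)$ is linear. The actions are constant on $\TT(\zeta)$ and are affine functions of $\zeta$, with $|z_{k_i}|^2=\zeta_i$ at $m$ marked sites.

ii)\ Let $\gamma:\R\to[0,1]^m$ be uniformly continuous and let $\delta>0$. For every small enough $c>0$ there is a solution of \eqref{res} in $\C^\Lambda$ such that
$$\operatorname{dist}\big(z(\tau),\TT(\gamma(c\tau))\big)\le\delta\qquad\text{for all }\tau\in\R .$$
\end{theorem}

Thus an arbitrarily small perturbation, in any norm, of one of these tori produces a drift of order one of the actions, along any itinerary.

\subsection{The full equation}
\begin{theorem}\label{t3}
Let $V$ be a trigonometric vector field on $\T^m$ and let $y(\tau)$ be an orbit of $V$. Consider the inequalities, for $1\le i\le m$,
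\begin{equation}\label{follow}
\Big|\frac{|u_{k_i}(t)|^2}{\e^2}-\frac{1+\sin y_i(\e^2t)}2\Big|\le\delta,\qquad
\Big|\frac{|u_{k'_i}(t)|^2}{\e^2}-\frac{1+\cos y_i(\e^2t)}2\Big|\le\delta .
\end{equation}

i)\ On the square torus take the sites of Theorem \ref{t1}. There are $z^0\in\C^\Lambda$ and $c>0$ such that, for all small $\e$, the solution of \eqref{nls} with $u(0)=\e z^0$ satisfies \eqref{follow} with $\delta=\e$ for $|t|\le c\,\e^{-2}|\log\e|$.

ii)\ On any flat torus, for all $\e,\delta,T>0$, there are sites $k_i,k'_i$ and a solution of \eqref{nls} which satisfies \eqref{follow} for $|t|\le T$. Its initial datum is a trigonometric polynomial with $\|u(0)\|_0\le C\e$, where $C$ depends only on $V$.

iii)\ On the square torus take the tori of Theorem \ref{t2}. For every continuous $\gamma:[0,1]\to[0,1]^m$ and all $\delta>0$, $a\geq0$, there is $T$ such that, for all small $\e$, some solution of \eqref{nls} satisfies
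$$\operatorname{dist}_{W_a}\big(\e^{-1}e^{-\ii t\Delta}u(t),\,\TT(\gamma(\e^2t/T))\big)\le\delta,\qquad 0\le t\le T\e^{-2}.$$
\end{theorem}

In the sense of Baire, a typical solution displays all these motions, on different modes and time scales.

\begin{theorem}\label{t4}
On any flat two dimensional torus there is a residual set of initial data in $W_0$ whose solutions are global and have the following property. For every $m$, every continuous $\gamma:[0,1]\to[0,1]^m$ and every $\delta>0$, there are sites $k_1,\dots,k_m$ and numbers $\e>0$, $T>1/\delta$ such that
\begin{equation}\label{gen}
\big|\e^{-2}|u_{k_i}(tT)|^2-\gamma_i(t)\big|<\delta,\qquad 0\le t\le1,\quad 1\le i\le m .
\end{equation}
\end{theorem}

Finally, on $\R\times\T^2$, with $\T^2$ square, a single orbit is followed forever. Write $U=\sum_k\int\hat U_k(\xi)e^{\ii\xi x_0}e^{\ii k\cdot x}d\xi$, where $x_0\in\R$.

\begin{theorem}\label{t5}
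Let $V$, $y(\tau)$ and the sites $k_i,k_i'$ be as in Theorem \ref{t3} i). For every small $\e$ there is a solution $U(t)$, $t\ge1$, of \eqref{nls} on $\R\times\T^2$ such that
$$\lim_{t\to+\infty}\Big(\e^{-2}\int_{-1}^1|\hat U_{k_i}(t,\xi)|^2d\xi-1-\sin y_i(\pi\e^2\log t)\Big)=0 ,$$
and similarly with $k'_i$ and $\cos y_i$.
\end{theorem}

{\bf Outline of the proof.} In \S\ref{graph} we state the geometric result, Theorem \ref{geo}, and compute the normal form on the resulting sites. In \S\ref{pf12} we choose the graph and prove Theorems \ref{t1} and \ref{t2}. In \S\ref{pf345} we pass to the full equation. Part 2 contains the proof of Theorem \ref{geo} and involves no dynamics.

\part{The study of the dynamics}

\section{Graph representation}\label{graph}
\subsection{Configurations}
It is convenient to separate the combinatorics of the rectangles from their position in the lattice.

\begin{definition}
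A \emph{configuration} is a finite set $S$ with a family of \emph{quadrilaterals}. A quadrilateral consists of four distinct elements of $S$, cyclically ordered up to reversal. A triple $(k',k,k'')$ of consecutive vertices of a quadrilateral is a \emph{corner}, and we require that no corner belong to two quadrilaterals. The \emph{model system} is the system \eqref{res} on $\C^S$, with $R$ running over the quadrilaterals.
\end{definition}

The model system conserves the mass, so its solutions are global.

\begin{definition}
Fix a flat torus and $0<\eta\le1$. An \emph{$\eta$--realization} of $S$ is a bijection of $S$ with a subset $\Lambda\subset\Z^2$ which sends the quadrilaterals to parallelograms, and such that for $k',k''\ne k$ in $\Lambda$
$$|\pr{k'-k}{k''-k}|\le\eta\ \text{ if $(k',k,k'')$ is a corner},\qquad |\pr{k'-k}{k''-k}|\ge\eta^{-1}\ \text{ otherwise}.$$
It is \emph{exact} if the product vanishes at all corners.
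\end{definition}

In an exact realization the only right angles of $\Lambda$ are the corners, and the fourth vertex of each of them lies in $\Lambda$. Hence, on the square torus, $\C^\Lambda$ is invariant under \eqref{res} and the restricted system is the model system.

\subsection{Summary of the geometric results}
All our graphs are finite and without loops. They may have multiple edges.

\begin{theorem}\label{geo}
Let $\G$ be a connected graph. There is a configuration $S$ whose elements are divided into non empty classes $P_v,Q_v,R_v$, indexed by the vertices $v$ of $\G$, with the following properties.

i)\ The quadrilaterals through an element of $S$, described by the classes of their vertices in cyclic order, are exactly these:
\begin{itemize}
\item for an element of $P_v$: one of type $(P_v,P_v,P_v,P_v)$ and, for each edge $vv'$, one of type $(P_v,Q_v,Q_{v'},P_{v'})$;
\item for an element of $Q_v$: one of type $(Q_v,Q_v,R_v,R_v)$ and, for each edge $vv'$, one of type $(P_v,Q_v,Q_{v'},P_{v'})$;
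\item for an element of $R_v$: one of type $(Q_v,Q_v,R_v,R_v)$.
\end{itemize}

ii)\ On every flat torus $S$ has an $\eta$--realization for every $\eta\in(0,1]$. On the square torus it can be chosen exact.
\end{theorem}

\subsection{The reduced equations}
Consider the vectors $z\in\C^S$ which take constant values $p_v,q_v,r_v$ on the classes $P_v,Q_v,R_v$. By {\it i)} they form an invariant subspace, on which the model system is
\begin{equation}\label{pqr}
\begin{aligned}
\ii\dot p_v&=(2M+|p_v|^2)\,p_v+2q_v\sum_{v'\sim v}p_{v'}\bar q_{v'},\\
\ii\dot q_v&=(2M+2|r_v|^2-|q_v|^2)\,q_v+2p_v\sum_{v'\sim v}\bar p_{v'}q_{v'},\\
\ii\dot r_v&=(2M+2|q_v|^2-|r_v|^2)\,r_v .
\end{aligned}
\end{equation}
The sums run over the edges at $v$, counted with multiplicity.

Assume now that $\G$ is bipartite, with sides $s(v)=\pm1$. Put $\chi_v=1$ if $s(v)=1$ and $\chi_v=\ii$ if $s(v)=-1$. Given \emph{masses} $\rho_v\ge0$, set
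\begin{equation}\label{ansatz}
p_v=\sqrt{\rho_v}\,e^{\ii\alpha_v}\cos\frac{\Theta_v}2,\quad
q_v=\sqrt{\rho_v}\,e^{\ii\alpha_v}\chi_v\sin\frac{\Theta_v}2,\quad
r_v=\sqrt{\frac{\rho_v}2}\,e^{\ii\beta_v}.
\end{equation}

\begin{lemma}\label{spin}
Formula \eqref{ansatz} gives a solution of \eqref{pqr} whenever
\begin{equation}\label{angles}
\dot\Theta_v=2s(v)\sum_{v'\sim v}\rho_{v'}\sin\Theta_{v'},
\end{equation}
$\dot\alpha_v=-2M-|p_v|^2$ and $\dot\beta_v=-2M-2|q_v|^2+|r_v|^2$.
\end{lemma}
\begin{proof}
The equation for $r_v$ is clear. The key identity is
$$2|r_v|^2-|q_v|^2=\rho_v-|q_v|^2=|p_v|^2 .$$
It shows that the first terms on the right of the equations for $p_v$ and $q_v$ are both accounted for by $\dot\alpha_v$. Next, $2p_{v'}\bar q_{v'}=\bar\chi_{v'}\rho_{v'}\sin\Theta_{v'}$, and for adjacent vertices $\chi_v\bar\chi_{v'}=-\ii s(v)$. Let $\Sigma$ denote the sum in \eqref{angles}. What remains of the two equations, up to the factors $\sqrt{\rho_v}e^{\ii\alpha_v}$ and $\sqrt{\rho_v}e^{\ii\alpha_v}\chi_v$, is
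$$-\frac\ii2\,\dot\Theta_v\sin\frac{\Theta_v}2=-\ii s(v)\,\Sigma\,\sin\frac{\Theta_v}2,\qquad
\frac\ii2\,\dot\Theta_v\cos\frac{\Theta_v}2=\ii s(v)\,\Sigma\,\cos\frac{\Theta_v}2 .$$
Both follow from \eqref{angles}.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{pf12}
\subsection{One--way couplings}
The coupling matrix in \eqref{angles} is skew symmetric. The next lemma removes this restriction.

\begin{lemma}\label{oneway}
Let $J$ be a finite set and let $(B_{jl})_{j,l\in J}$ be any integer matrix. There is a connected bipartite graph with vertices $(j,s,\sigma)\in J\times\{\pm1\}^2$ and sides $s$, with the following property. Let $\rho_j\ge0$ and let $\theta$ solve
\begin{equation}\label{theta}
\dot\theta_j=4\sum_{l\in J}B_{jl}\,\rho_l\sin\theta_l .
\end{equation}
Then \eqref{angles} is solved by
\begin{equation}\label{copies}
\rho_{(j,s,\sigma)}=\rho_j,\qquad\Theta_{(j,s,1)}=\theta_j,\qquad\Theta_{(j,s,-1)}=\theta_j+\pi .
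\end{equation}
\end{lemma}
\begin{proof}
Take an integer $C>2\max|B_{jl}|$ and join $(j,1,\sigma)$ to $(l,-1,\sigma')$ by
$$C+\sigma'B_{jl}-\sigma B_{lj}$$
edges. This number is positive, so the graph is connected. We have $\sin\Theta_{(j,s,\sigma)}=\sigma\sin\theta_j$. The right hand side of \eqref{angles} at $(j,1,\sigma)$ is therefore
$$2\sum_{l,\sigma'}(C+\sigma'B_{jl}-\sigma B_{lj})\,\sigma'\rho_l\sin\theta_l=4\sum_lB_{jl}\rho_l\sin\theta_l .$$
At $(l,-1,\sigma')$ it is
$$-2\sum_{j,\sigma}(C+\sigma'B_{jl}-\sigma B_{lj})\,\sigma\rho_j\sin\theta_j=4\sum_jB_{lj}\rho_j\sin\theta_j .\qedhere$$
\end{proof}

\subsection{Theorem \ref{t1}}\label{sim}
Let $J=J_0\sqcup J_1$. The set $J_1$ of \emph{drivers} consists of the pairs $j=(i,a)$ with $1\le i\le m$, $a\in\Z^m$, $|a|_\infty\le d$, and we put $a_j=a$. The set $J_0$ of \emph{observers} contains, for each $i$, two elements $j$ with $a_j=e_i$, one with $\varphi_j=-\pi/2$ and one with $\varphi_j=0$. Define
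$$B_{jl}=a_j\cdot e_i\quad\text{if }l=(i,a)\in J_1,\qquad B_{jl}=0\quad\text{if }l\in J_0 .$$
Let $\G$ be the graph of Lemma \ref{oneway}, let $S$ be the configuration of Theorem \ref{geo}, and let $\Lambda$ be an exact realization. All of these depend only on $m$ and $d$.

A trigonometric vector field of degree $\le d$ can be written as
\begin{equation}\label{V}
V_i(y)=4\sum_{|a|_\infty\le d}\rho_{(i,a)}\sin(a\cdot y+\varphi_{(i,a)}),\qquad\rho_{(i,a)}\ge0 .
\end{equation}
This defines the masses and phases of the drivers. The masses of the observers are free. If $\dot y=V(y)$, then the angles
\begin{equation}\label{thetay}
\theta_j=a_j\cdot y+\varphi_j,\qquad j\in J,
\end{equation}
solve \eqref{theta}. By Lemmas \ref{oneway} and \ref{spin}, formulas \eqref{thetay}, \eqref{copies} and \eqref{ansatz} turn every orbit of $V$ into a solution of the model system, with arbitrary initial values of $\alpha$ and $\beta$.

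Now give mass $1$ to all the observers, and let $\TT_V$ be the set of the vectors so obtained for all $y\in\R^m$, $\alpha$ and $\beta$. Adding $2\pi$ to $\Theta_v$ is the same as adding $\pi$ to $\alpha_v$, so the set of vectors lying over $y$ depends only on the class of $y$ in $\T^m$. As marked sites take elements of $P_{(j,1,1)}$, $j\in J_0$. Their action is $\frac12(1+\cos\theta_j)$, which gives {\it i)}.

In particular $z\in\TT_V$ determines $y\in\T^m$ smoothly. Given $y$, it determines smoothly the angles $\alpha_v,\beta_v$ with $\rho_v>0$. So $\TT_V$ is a compact submanifold, and it is a principal torus bundle over $\T^m$. The speeds in Lemma \ref{spin} do not depend on $\alpha$ and $\beta$. This proves {\it ii)} and {\it iii)}. \qed

\begin{proof}[Proof of Corollary \ref{c1}]
{\it i)}\ We follow the argument of \cite{TdL}. Embed the manifold $X$ in the open cube. Identify a tubular neighbourhood with the normal bundle, lift the given field by a metric connection, and add a large negative multiple of the radial field of the fibres. After a cut--off we have a smooth field on $\T^m$ for which $X$ is $(r+1)$--normally hyperbolic. Approximate it in $C^{r+1}$ by a trigonometric field $V$. By the persistence theorem for normally hyperbolic manifolds \cite[Theorem 4.1]{HPS}, $V$ has an invariant manifold which is $C^{r+1}$ close to $X$. The field induced on it is $C^r$ close to the given one.

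{\it ii)}\ Let $\dot Y=F(Y)$ be the system, and let the compact set lie in $(-L,L)^m$. Put $Y_i=L\sin y_i$ and
$$V_i(y)=L^{-1}F_i(Y)\prod_{j\ne i}\cos y_j .$$
Then $V$ is trigonometric, and $\dot Y=F(Y)\prod_j\cos y_j$. The last factor is bounded below by a positive constant on the compact set.
\end{proof}

\subsection{A chaotic driver}
For Theorem \ref{t2} we need one fixed system which can imitate any bounded signal on average.

\begin{lemma}\label{driver}
There are a trigonometric vector field $X$ and a trigonometric polynomial $g$ on $\T^3$ with the following property. For every $\delta_1>0$ there is $K$ such that, for every continuous $h:\R\to[-2,2]$, some orbit $x(t)$ of $X$ satisfies
\begin{equation}\label{aver}
\Big|\int_s^t\big(g(x(t'))-h(t')\big)dt'\Big|\le K+\delta_1|t-s|\qquad\text{for all }s,t .
\end{equation}
\end{lemma}
\begin{proof}
Take a smooth vector field on $\T^2$, $2\pi$--periodic in time, whose period map has a Smale horseshoe. Horseshoes persist under $C^1$ small perturbations (see \cite{KH}), so we may assume that the field is a trigonometric polynomial in space and time. Let $X$ be its suspension on $\T^3$. The period map has a compact invariant set on which it is conjugate to the full shift on $\{+,-\}^\Z$. Let $x_\omega(t)$ be the orbit with itinerary $\omega$.

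The two constant itineraries give disjoint closed orbits, so we can choose $g$ with mean values $+2$ and $-2$ on them. The function $\omega\mapsto\int_0^{2\pi}g(x_\omega)dt$ is uniformly continuous. Hence there is $\ell$ such that, during any block of $\ell$ equal symbols $\pm$, the mean of $g(x_\omega)$ is within $\delta_1$ of $\pm2$, whatever the other symbols are.

Cut the time axis into intervals $I_b$, $b\in\Z$, of length $2\pi\ell$, and use a constant symbol $\omega_b$ on each. The number $4\pi\ell\,\omega_b-\int_{I_b}h$ has modulus $\le8\pi\ell$, and it is zero or has the sign $\omega_b$. Choose the $\omega_b$ one after the other, starting from $0$ in both directions, each with the sign opposite to the current partial sum. All the partial sums then stay in $[-8\pi\ell,8\pi\ell]$, and \eqref{aver} follows.
\end{proof}

For $0<\nu\le 1$ consider on $\T^{4m}=(\T^3\times\T)^m$ the trigonometric field $V^\nu$:
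\begin{equation}\label{track}
\dot x_i=X(x_i),\qquad\dot y_i=\nu\big(g(x_i)-\sin y_i\big),\qquad 1\le i\le m .
\end{equation}

\begin{lemma}\label{tracking}
Let $0<b<\pi/4$ and $0<\delta_2<b$. There is $\nu\in(0,1]$ with the following property. For every $C^1$ curve $y^*:\R\to[-\frac\pi2+2b,\frac\pi2-2b]^m$ with $|\dot y_i^*|\le\nu$, some orbit of \eqref{track} satisfies $|y_i(t)-y_i^*(t)|\le\delta_2$ for all $t\in\R$ and all $i$.
\end{lemma}
\begin{proof}
The equations decouple, so we drop the index $i$. Take $\delta_1=\frac12\delta_2\sin b$, then $K$ from Lemma \ref{driver}, then $\nu$ with $\nu K\le\frac12\delta_2$. Apply Lemma \ref{driver} to $h=\sin y^*+\dot y^*/\nu$.

Start at a time $t_0$ with $y(t_0)=y^*(t_0)$, and let $f=y-y^*$. As long as $|f|\le b$ we have
$$\dot f=\nu\big(g(x)-h\big)-\nu\lambda(t)f,\qquad \sin b\le\lambda(t)\le1 .$$
Fix $t>t_0$ and put $E(s)=\exp(-\nu\int_s^t\lambda)$ and $G(s)=\int_s^t(g(x)-h)$. Variation of constants and an integration by parts give
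$$f(t)=\nu\Big(E(t_0)G(t_0)+\int_{t_0}^tE'(s)G(s)\,ds\Big).$$
The bracket is the average of $G$ for a probability measure on $[t_0,t]$. The average of $t-s$ for this measure is $\int_{t_0}^tE\le(\nu\sin b)^{-1}$. By \eqref{aver},
$$|f(t)|\le\nu K+\delta_1/\sin b\le\delta_2<b .$$
So the bound persists for all $t\ge t_0$. Let $t_0\to-\infty$ and extract a convergent subsequence.
\end{proof}

\subsection{Theorem \ref{t2}}\label{pf2}
The degree of $V^\nu$ is bounded independently of $\nu$. Take the configuration of \S\ref{sim} for this degree and for the torus $\T^{4m}$. Give mass $1$ to the $m$ observers of $\sin y_i$, and mass $0$ to the other observers.

Apply \S\ref{sim} first to the zero vector field, so that all the drivers have mass $0$. Let $\TT(\zeta)$ be the set of the vectors \eqref{ansatz} with $y_i=\arcsin(2\zeta_i-1)$ and arbitrary $\alpha,\beta$. It is an invariant torus on which $\dot\alpha$ and $\dot\beta$ are constant. Its actions are the numbers $\zeta_i$, $1-\zeta_i$, $\frac12$ and $0$. This proves {\it i)}.

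For {\it ii)} we may replace $\gamma$, at the cost of an arbitrarily small uniform error, by a smooth curve with bounded derivative and with values in a compact subset of $(0,1)^m$. Put $y_i^*(t)=\arcsin(2\gamma_i(c_0t)-1)$. Choose $b$ according to the range of $\gamma$, then $\delta_2$ small, then $\nu$ from Lemma \ref{tracking}, and finally $c_0$ so small that $|\dot y_i^*|\le\nu$. We obtain an orbit $(x(t),y(t))$ of $V^\nu$ with $|y_i-y_i^*|\le\delta_2$.

For $\mu>0$ the curve $(x(\mu\tau),y(\mu\tau))$ is an orbit of $\mu V^\nu$. By \eqref{V} the drivers of this field have masses $O(\mu)$. In the corresponding solution $z(\tau)$ of the model system, the amplitudes of the drivers are $O(\sqrt\mu)$. The amplitudes of the observers are those of a point of $\TT(\zeta)$, with $\zeta_i=\frac12(1+\sin y_i(\mu\tau))$. Hence
$$\operatorname{dist}\big(z(\tau),\TT(\gamma(c_0\mu\tau))\big)\le C(\delta_2+\sqrt\mu),$$
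where $C$ does not depend on $\tau$, $\mu$ or $\delta_2$. Take $c=c_0\mu$. \qed

\section{Proof of Theorems \ref{t3}, \ref{t4} and \ref{t5}}\label{pf345}
\subsection{Approximation}
The arguments of this subsection are standard, cf.\ \cite{CKSTT,GG}. We include them in order to display the dependence on $\eta$.

\begin{lemma}\label{stab}
Let $w\in C([-T,T];W_a)$ satisfy $\|w\|_a\le R$, and let
$$\mathfrak e:=\sup_{|\tau|\le T}\Big\|w(\tau)-w(0)+\ii\int_0^\tau N(s,w(s))\,ds\Big\|_a .$$
Suppose that $\mathfrak e':=(\mathfrak e+\|v^0-w(0)\|_a)\,e^{3(R+1)^2T}<1$. Then the solution of \eqref{int} with $v(0)=v^0$ exists on $[-T,T]$, and $\|v-w\|_a\le\mathfrak e'$ there.
\end{lemma}
\begin{proof}
On the ball of radius $R+1$ the map $N(s,\cdot)$ is Lipschitz with constant $3(R+1)^2$. Apply Gronwall's inequality and the continuation principle.
\end{proof}

\begin{lemma}\label{resid}
Let $z$ be a solution of the model system of a configuration, placed in $\Z^2$ by an $\eta$--realization, and let $\|z\|_a\le R$. For $w=z$ we have
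$$\mathfrak e\le\eta\,\e^2(R^3+2TR^5)+\eta\,\e^{-2}T^2R^3 .$$
The last term is absent if the realization is exact.
\end{lemma}
\begin{proof}
In $N(s,z)$ the triples with $k_2\in\{k_1,k_3\}$ and the corners give exactly the right hand side of the model system, if we replace their exponentials by $1$. For the first triples the exponential is $1$. For a corner it differs from $1$ by at most $2\eta\e^{-2}|s|$, and this gives the last term.

Every other triple has an exponential of frequency at least $2(\eta\e^2)^{-1}$. We integrate by parts in $s$, use $\|\dot z\|_a\le R^3$, and sum over the triples. This gives the first term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $z(\tau)$ be a solution of the model system which lies over $y(\tau)$, as in \S\ref{sim}. Its norms are bounded, by conservation of mass.

{\it i)}\ Use the exact realization. Lemmas \ref{stab} and \ref{resid} give $\|v(\tau)-z(\tau)\|_a\le C\e^2e^{C|\tau|}$ as long as this is less than $1$. It is at most $\e^{3/2}$ for $|\tau|\le c|\log\e|$, if $c$ and $\e$ are small. Since $|u_k(t)|=\e|v_k(\e^2t)|$, \eqref{follow} follows.

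{\it ii)}\ Take $a=0$. Then the bound $R$ does not depend on the realization. For fixed $\e$, and a fixed time interval, $\mathfrak e\to0$ as $\eta\to0$. Choose $\eta$ small and apply Theorem \ref{geo} {\it ii)}.

{\it iii)}\ Extend $\gamma$ by constants outside $[0,1]$. Take the solution of Theorem \ref{t2} with accuracy $\delta/2$ in $W_a$, put $T=1/c$, and argue as in {\it i)}.
\end{proof}

\subsection{Theorem \ref{t4}}
Here we use \eqref{int} with $\e=1$. Shifting the Fourier indices by $h\in\Z^2$ maps solutions of \eqref{int} to solutions. We denote this shift by $v\mapsto v^h$.

\begin{lemma}\label{super}
Let $v,v'\in C([-T,T];W_0)$ solve \eqref{int}, and let $h=(L,L^2)$ with $L\in\Z$. For large $L$ the solution with datum $v(0)+v'(0)^h$ exists on $[-T,T]$. As $L\to\infty$, its distance in $W_0$ from
$$w(\tau)=e^{-2\ii M(v')\tau}\,v(\tau)+e^{-2\ii M(v)\tau}\,v'(\tau)^h$$
tends to zero uniformly in $\tau$.
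\end{lemma}
\begin{proof}
By Lemma \ref{stab} it suffices to show that $\mathfrak e\to0$. Expand $N(s,w)$. The triples taken from a single summand are accounted for by the equations of $v$ and $v'$. Next consider the mixed triples in which $k_2$ and one of $k_1,k_3$ come from the same summand and are equal. They add up to $2M(v')$ times the first summand plus $2M(v)$ times the second. Since the masses are conserved, they are accounted for by the two phase factors.

For every other mixed triple, the product $\pr{k_1-k_2}{k_3-k_2}$ is either $|h|^2+O(|h|)$, or $\pm\pr hl+O(1)$ with a fixed $l\ne0$. In both cases it tends to infinity in modulus. The integral of the corresponding term tends to zero, uniformly in $\tau$, by the Riemann--Lebesgue lemma. These integrals are dominated by a summable family which is independent of $h$, so their sum tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
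It is enough to consider countably many pairs $(\gamma,\delta)$. For one pair, let $\mathcal O$ be the set of data for which there are sites, $\e$ and $T>1/\delta$ such that the solution exists on $[-T,T]$ and satisfies \eqref{gen}. By Lemma \ref{stab}, $\mathcal O$ is open. We show that it is dense.

Trigonometric polynomials are dense in $W_0$. For the defocusing equation in dimension two they give global smooth solutions \cite{BGT}. Let $v$ be such a solution.

The construction of \S\ref{pf2} concerns only the model system. It gives a solution $z$ and a number $c>0$ such that the marked actions of $z(\tau)$ are within $\delta/3$ of $\gamma(c\tau)$ for $0\le c\tau\le1$. Given a small $\e$, put $T=1/(c\e^2)$ and choose $\eta$ small, as in the proof of Theorem \ref{t3} {\it ii)}. We obtain a solution of \eqref{nls} on $[-T,T]$ which satisfies \eqref{gen} with $2\delta/3$. Its datum has norm at most $C\e$, with $C$ independent of $\e$. Call $v'$ the corresponding solution of \eqref{int} with parameter $1$.

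The set $v([-T,T])$ is compact in $W_0$, so $v_{k_i+h}(\tau)\to0$ uniformly as $L\to\infty$. By Lemma \ref{super}, for large $L$ the datum $v(0)+v'(0)^h$ belongs to $\mathcal O$, with the sites $k_i+h$. It is within $C\e$ of $v(0)$. So $\mathcal O$ is dense, and Baire's theorem applies. Since $T>1/\delta$, the data in the intersection have global solutions.
\end{proof}

\subsection{Theorem \ref{t5}}
We use the modified wave operators of Hani, Pausader, Tzvetkov and Visciglia \cite[Theorem 1.2]{HPTV}, in the following special case. Let $G_0$ be a Schwartz function on $\R\times\T^2$ and let $\e$ be small enough. Define $G(\tau)$ by requiring that $G(0)=\e G_0$ and that $(\hat G_k(\tau,\xi))_k$ solve \eqref{res} for each $\xi$. Then there is a solution $U$ of \eqref{nls}, with $\kappa=1$, such that
$$\|U(t)-e^{\ii t\Delta}G(\pi\log t)\|_{H^{30}(\R\times\T^2)}\to0\qquad\text{as }t\to+\infty .$$

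Let $z(\tau)\in\TT_V$ lie over $y(\tau)$, and let $\phi\in C_c^\infty(\R)$ be real and equal to $1$ on $[-1,1]$. Since \eqref{res} is homogeneous of degree three, we can take
$$\hat G_k(\tau,\xi)=\e\phi(\xi)\,z_k\big(\e^2\phi(\xi)^2\tau\big).$$
The linear flow preserves $|\hat G_k(\tau,\xi)|$. By Plancherel's theorem,
$$\int_{-1}^1|\hat U_k(t,\xi)|^2d\xi=2\e^2|z_k(\pi\e^2\log t)|^2+o(1),$$
and we conclude by Theorem \ref{t1} {\it i)}. \qed

\part{The combinatorial and geometric theorems}

\section{A graph problem}\label{comb}
In this section we construct the configuration and prove Theorem \ref{geo} {\it i)}. We call \emph{colors} the edges of $\G$. Fix a positive multiple $N$ of $4$ which is at least the number of colors, and identify the colors with distinct elements of $\Z/N$.

\subsection{The base}
Let $A$ be a set of $3N$ points, $N$ of each of three kinds $P,Q,R$. Divide it into disjoint \emph{base quadrilaterals}: $N/4$ of type $(P,P,P,P)$ and $N/2$ of type $(Q,Q,R,R)$. Number the points of kind $P$ as $a_i$ and those of kind $Q$ as $b_i$, with $i\in\Z/N$.

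A \emph{link} of color $f$ is a pair $e=\{a_i,b_{i+f}\}$. Distinct colors give distinct pairs. Each point of kind $P$ or $Q$ lies in exactly one link of each color. The two points of a link lie in different base quadrilaterals. Let $\mathcal L$ be the set of links.

\subsection{The ambient configuration}
Let $\tilde S$ be the set of pairs $(a,Y)$ with $a\in A$ and $Y\subset\mathcal L$. It has two sorts of quadrilaterals:
\begin{enumerate}
\item a base quadrilateral, with $Y$ fixed;
\item $(a,Y),\ (b,Y),\ (b,Y\triangle\{e\}),\ (a,Y\triangle\{e\})$, for a link $e=\{a,b\}$.
\end{enumerate}
Any three vertices of a quadrilateral determine it, so $\tilde S$ is a configuration.

\subsection{The labels}
Let $\mathbb F$ be the vector space over $\Z/2$ with basis the vertices of $\G$. For a link $e$ whose color joins $v$ and $v'$, put $\partial e=v+v'\in\mathbb F$. Fix a vertex $v_0$ and define
$$v(Y):=v_0+\sum_{e\in Y}\partial e,\qquad S:=\{(a,Y)\in\tilde S\ :\ v(Y)\text{ is a vertex of }\G\}.$$
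The quadrilaterals of $S$ are those of $\tilde S$ which are contained in $S$. We put $(a,Y)$ in the class $P_v$, $Q_v$ or $R_v$, according to the kind of $a$, where $v=v(Y)$. Since $\G$ is connected, every vertex is of the form $v(Y)$, and so no class is empty.

Let $(a,Y)\in S$ and $v=v(Y)$. Its quadrilateral of the first sort lies in $S$, and has type $(P_v,P_v,P_v,P_v)$ or $(Q_v,Q_v,R_v,R_v)$. Points of kind $R$ lie on no link. If $a$ has kind $P$ or $Q$, it has one quadrilateral of the second sort in $\tilde S$ for each color. For the corresponding link $e$ we have $v(Y\triangle\{e\})=v+\partial e$. If the color is an edge $vv'$ at $v$, this is the vertex $v'$. The quadrilateral then lies in $S$ and has type $(P_v,Q_v,Q_{v'},P_{v'})$. If the color does not contain $v$, this is a sum of three distinct vertices, and the quadrilateral is not in $S$. This proves Theorem \ref{geo} {\it i)}.

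\begin{remark}\label{closed}
Membership in $S$ depends only on $Y$, and any three vertices of a quadrilateral of $\tilde S$ exhibit all the values of $Y$ occurring in it. So a corner of $\tilde S$ contained in $S$ is a corner of $S$. Hence every $\eta$--realization of $\tilde S$ restricts to one of $S$, and exactness is preserved.
\end{remark}

\section{Main geometric theorem}
By Remark \ref{closed}, Theorem \ref{geo} {\it ii)} follows from the next statement.

\begin{proposition}
On every flat torus $\tilde S$ has an $\eta$--realization for every $\eta\in(0,1]$. On the square torus it can be chosen exact.
\end{proposition}

We use one elementary fact. Given $w\in\Z^2\setminus\{0\}$, there are arbitrarily long $t\in\Z^2$ with $|\pr tw|\le\eta$. This follows from Dirichlet's approximation theorem. On the square torus we can take $\pr tw=0$. We call such a vector $t$ \emph{transverse} to $w$. As $|t|\to\infty$, its direction tends to the line $w^\perp$. Put $\Gamma=\eta^{-1}+1$.

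\subsection{Placing the base}
We first embed $A$ in $\Z^2$. For a link $e=\{a,b\}$ we write $w_e=a-b$.

\begin{lemma}\label{base}
We can place $A$ in $\Z^2$ so that the base quadrilaterals are parallelograms with transverse sides, and:

i)\ $|\pr{a'-a}{a''-a}|\ge\Gamma$ for $a',a''\ne a$ in $A$, unless $(a',a,a'')$ is a corner of a base quadrilateral;

ii)\ $\pr{w_e}{w_{e'}}\ne0$ for all links $e,e'$;

iii)\ $w_e$ is not parallel to $x-x'$ for distinct $x,x'\in A$, unless $\{x,x'\}=e$.
\end{lemma}
\begin{proof}
Choose for each base quadrilateral a long side and a long transverse side. Then {\it i)} holds for three points of the same parallelogram. Let the sizes increase rapidly, so that no non zero vector is a difference of vertices in two distinct parallelograms.

Now translate each parallelogram $\Pi$ by a variable vector $h_\Pi\in\Z^2$. A difference of two distinct points of $A$ is either a non zero constant, or of the form $h_\Pi-h_{\Pi'}+{\rm const}$ with $\Pi\ne\Pi'$. Each $w_e$ is of the second form. The scalar product of a difference of the second form with any non zero difference is a non constant polynomial in the $h_\Pi$. This covers the products in {\it ii)} and the remaining products in {\it i)}.

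The determinants $\det(w_e,x-x')$ in {\it iii)} are also non constant. This is clear if $x-x'$ is constant, or if it joins a pair of parallelograms different from the pair joined by $e=\{a,b\}$. Otherwise we may assume that $x$ lies in the parallelogram of $a$ and $x'$ in that of $b$. Then the determinant equals $\det(w_e,(x-a)-(x'-b))$. The second argument is constant, and by our choice of sizes it vanishes only when $x=a$ and $x'=b$.

We have finitely many non constant polynomials. Choose an integer point at which none of their leading homogeneous parts vanishes, and multiply it by a large integer. All the polynomials then have modulus at least $\Gamma$.
\end{proof}

\subsection{Placing the links}
Fix $A$ as in Lemma \ref{base} and order the links. Choose vectors $t_e$ transverse to $w_e$, and place the element $(a,Y)$ at the site
$$a+\sum_{e\in Y}t_e .$$
The quadrilaterals of both sorts become parallelograms. The product at each corner has modulus at most $\eta$, and it vanishes on the square torus.

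We let the $t_e$ vary along a sequence such that $|t_e|\to\infty$ for all $e$, and $|t_e|/|t_{e'}|\to0$ for $e<e'$. It remains to show that all the other products eventually have modulus at least $\eta^{-1}$.

Take three elements $(a',Y')$, $(a,Y)$, $(a'',Y'')$, the first and the last being different from the middle one. The two differences of their sites are
$$D=a'-a+\sum_e\epsilon_et_e,\qquad D'=a''-a+\sum_e\epsilon'_et_e,\qquad\epsilon_e,\epsilon'_e\in\{0,\pm1\}.$$

{\it Case 1: $\epsilon\ne0$ and $\epsilon'\ne0$.} Let $e$ and $e'$ be the last links in the supports of $\epsilon$ and $\epsilon'$. The directions of $D$ and $D'$ tend to $w_e^\perp$ and $w_{e'}^\perp$. Since we are in a plane, these lines are not orthogonal, by Lemma \ref{base} {\it ii)}. Both lengths tend to infinity, so $|\pr D{D'}|\to\infty$.

In the remaining cases we may assume, by symmetry, that $\epsilon'=0$. Then $D'=a''-a$ is a fixed non zero vector.

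{\it Case 2: $\epsilon_e\ne0$ for some link $e\ne\{a,a''\}$.} Take the last such link. By Lemma \ref{base} {\it iii)}, $|\pr{t_e}{D'}|$ is of the order of $|t_e|$. The earlier links and the term $a'-a$ contribute $o(|t_e|)$ to $\pr D{D'}$. The link $\{a,a''\}$, if it is present, contributes at most $\eta$. So again $|\pr D{D'}|\to\infty$.

{\it Case 3: $\epsilon=0$.} The triple is a translate of a triple of $A$. By Lemma \ref{base} {\it i)}, either it is a corner of the first sort, or $|\pr D{D'}|\ge\Gamma$.

{\it Case 4: $e=\{a,a''\}$ is a link and is the support of $\epsilon$.} If $a'=a$, the triple is a corner of the second sort. Suppose that $a'\ne a$. Then $(a',a,a'')$ is not a corner of a base quadrilateral, because $a$ and $a''$ lie in different ones. Hence
$$|\pr D{D'}|\ge|\pr{a'-a}{a''-a}|-\eta\ge\Gamma-\eta\ge\eta^{-1}.$$

There are finitely many triples, so some choice of the $t_e$ works for all of them. Taking the first and the last element equal, we see that $D\ne0$, so distinct elements of $\tilde S$ have distinct sites. This proves the Proposition and completes the proof of Theorem \ref{geo}. \qed

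\end{document}
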